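\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\pr}{\par\noindent{\bf [Proof]}\quad}
\newcommand{\prend}{\hfill$\square$\par\medskip}
\newcommand{\1}{{\bf 1}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}

\begin{document}
\title{Rationality and finiteness of vertex operator algebras of moonshine type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

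\begin{abstract}
We prove that every vertex operator algebra of moonshine type is rational, holomorphic and determined by its Griess algebra, and that there are only finitely many of them up to isomorphism.
\end{abstract}

\section{Introduction}
There are exactly $70$ strongly rational holomorphic vertex operator algebras (VOAs) of central charge $24$ with nonzero weight one space; see \cite{MS} and the references there. The case where this space vanishes is the subject of the uniqueness conjecture of Frenkel, Lepowsky and Meurman \cite{FLM} for the moonshine VOA $V^\natural$.

Throughout the paper, $V=\oplus_{n\ge0}V_n$ is a complex VOA of central charge $24$ with $V_0=\bC\1$, $V_1=0$ and a nonsingular invariant bilinear form, normalized by $\langle\1,\1\rangle=1$. We put $d_n=\dim V_n$. We say that $V$ is {\it of moonshine type} if $\sum_nd_nq^{n-1}$ equals $J=j-744$. Neither unitarity nor any condition on modules is assumed. In the form used by Miyamoto \cite{Mi}, the conjecture reads as follows.

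\medskip\noindent
{\bf Uniqueness conjecture.} {\it Every VOA of moonshine type is isomorphic to $V^\natural$.}
\medskip

This is known under extra hypotheses, such as the existence of a Virasoro frame \cite{LY} or of an isomorphism with the Griess algebra of $V^\natural$ \cite{DGL}. Without extra hypotheses, Miyamoto \cite{Mi} proved that a VOA of moonshine type satisfies $C_2(V)=\sum_{n\ge5}V_n+L(-1)V$. Our first theorem adds rationality and holomorphicity to his conclusion. It also replaces the hypothesis on the whole character by two equations between dimensions.

\begin{thm}\label{Main1}
We always have
\begin{equation}\label{ineq}
d_5\ge d_4+\binom{d_2}{2},\qquad d_7\ge d_5+d_2d_3,
\end{equation}
and the following conditions are equivalent.\\
(a) Equality holds in both parts of \eqref{ineq}.\\
(b) $V$ is of moonshine type.\\
(c) $V$ is $C_2$-cofinite and rational, and $V$ is its only simple module.\\
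If they hold, then $V$ is generated by $V_2$ and $C_2(V)=\sum_{n\ge5}V_n+L(-1)V$.
\end{thm}

Thus the conjecture above is equivalent to its usual version for strongly rational holomorphic VOAs. Our second theorem proves it up to a finite ambiguity.

\begin{thm}\label{Main2}
(1) If $V$ and $V'$ are of moonshine type, then every isomorphism $V_2\to V'_2$ of Griess algebras extends uniquely to an isomorphism $V\to V'$.\\
(2) There are only finitely many isomorphism classes of VOAs of moonshine type. Each of them is defined over a number field and has a finite automorphism group.
\end{thm}

In particular, there are only finitely many strongly rational holomorphic VOAs of central charge $24$. To our knowledge, this was open even for unitary VOAs. The proof shows that the Griess algebra of $V$ is rigid. Rigidity is conjectured for all strongly rational VOAs and is proved for affine VOAs of positive integral level in \cite{LQ}. Once Theorem \ref{Main1} is known, the finiteness of $\Aut(V)$ also follows from Han's theorem on derivations \cite{Ha}.

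We do not prove that the number of classes is one. Carpi and Codogni \cite{CC} deduce uniqueness from a conjecture on the slope of the moduli space of curves together with two conjectures on the monster orbifold of $V^\natural$. In the Appendix we show that the slope conjecture alone suffices.

Section 2 follows Miyamoto's method of counting primary vectors in root spaces of Borcherds's Lie algebra. We give the proofs because our hypothesis is weaker and because we need an exact relation in weight $6$. In Section 3 this relation yields a differential equation for the characters of all modules. For $V^\natural$, the equation and its origin in weight $6$ are known from work of Gaberdiel and Keller \cite{G,GK} and of Tuite \cite{T}. Section 4 rests on the trace formulae of Norton \cite{N} and Matsuo \cite{Ma}, in the generality pointed out by H\"ohn \cite{Ho}. The recursion for correlation functions used there is close to Roitman's \cite{R}, and the passage from rigidity to finiteness is the classical one for Lie algebras \cite{NR}.

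\section{Borcherds's Lie algebra and relations of low weight}
Let $V_k^p$ be the space of primary vectors of weight $k$, and let $\cL_k$ be the simple Virasoro module of central charge $24$ and lowest weight $k$. By the Kac determinant formula, $\cL_k$ is a Verma module for $k>0$, and $\cL_0$ is the universal vacuum module. The space $V_k^p$ is the orthogonal complement of $\sum_{n>0}L(-n)V_{k-n}$ in $V_k$. By induction on $k$, each $V^p_k$ is therefore nonsingular and
$$V=\oplus_k\,V_k^p\otimes\cL_k .$$

For $u\in V_i^p$ and $v\in V_j^p$, write the $k$-th component of $Y(u,z)v$ as $\sum_{n\ge0}w_nz^{k+n-i-j}$, and set $\pi_k(u\otimes v)=w_0\in V_k^p$. Note that $\pi_0(u\otimes v)=0$ if $i\ne j$. For $m>0$ we have
$$L(m)w_n=(k+n-j+m(i-1))\,w_{n-m}.$$
Since $\cL_k$ is simple, these equations express $w_n$ as the image of $w_0$ under a Virasoro operator depending only on $i,j,k,n$. We need three solutions, which are also computed in \cite{Mi}:
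\begin{align}
(i,j,k)=(2,2,3):&\quad w_2=\tfrac{17}{141}L(-2)w_0+\tfrac{11}{94}L(-1)^2w_0,\label{w1}\\
(i,j,k)=(2,3,2):&\quad w_2=\tfrac{6}{41}L(-2)w_0+\tfrac{1}{164}L(-1)^2w_0,\label{w2}\\
(i,j,k)=(2,2,0):&\quad w_6=\langle u,v\rangle\,\theta,\label{w3}
\end{align}
where
$$196883\,\theta=\bigl(3492L(-6)+\tfrac{15623}{12}L(-4)L(-2)+\tfrac{1271}{2}L(-3)^2+124L(-2)^3\bigr)\1 .$$

Let ${\rm II}_{1,1}=\bZ^2$ with $((m,n),(m',n'))=-mn'-nm'$. Borcherds's Lie algebra $\fg=\oplus_\alpha\fg^\alpha$ is the space of primary vectors of weight one in $V\otimes V_{{\rm II}_{1,1}}$ modulo the radical of its bilinear form, with the $0$-product as bracket \cite{B}. It has a nonsingular invariant form pairing $\fg^\alpha$ with $\fg^{-\alpha}$. We normalize this form to agree with the lattice form on $\fg^0=\bC\otimes{\rm II}_{1,1}$.

As a vector space, $\fg^\alpha$ depends only on the Virasoro action and the form. Hence $\fg^\alpha=\oplus_kV_k^p\otimes H^\alpha_k$, where $H_k^\alpha$ is obtained from $\cL_k$ by the same construction. The no-ghost theorem \cite[Theorem 5.1]{B}, applied to $\cL_k$, says that
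$$\dim H_k^{(m,n)}=\dim(\cL_k)_{mn+1}\qquad\mbox{for }(m,n)\ne(0,0).$$
In particular, $\dim\fg^{(m,n)}=d_{mn+1}$ for these degrees, and $\fg^{(0,n)}=0$ for $n\ne0$.

The next lemma is a small part of Jurisich's theorem on free subalgebras \cite{J}. The direct proof needs no real form.

\begin{lmm}\label{Inj}
For $m>0$, the bracket maps the part of degree $(2,m)$ of $\Lambda^2(\oplus_n\fg^{(1,n)})$ injectively into $\fg^{(2,m)}$. In particular, \eqref{ineq} holds.
\end{lmm}

\pr
Let $x,y,x',y'$ have degrees $\alpha,\beta,-\alpha',-\beta'$, where $\alpha,\beta,\alpha',\beta'$ have first coordinate $1$ and $\alpha+\beta=\alpha'+\beta'=(2,m)$. Since $\fg^{(0,n)}=0$ for $n\neq0$, we have $[x,x']=(x,x')\alpha$ and $[y,x']=(y,x')\beta$. As $(\alpha,\beta)=-m$, the Jacobi identity gives
$$([x,y],[x',y'])=([[x,y],x'],y')=-m\bigl((x,x')(y,y')-(y,x')(x,y')\bigr).$$
The right side is a nonsingular pairing of exterior squares, so the bracket is injective. Comparing dimensions for $m=2,3$ gives \eqref{ineq}.
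\prend

In the rest of this section we assume condition (a). Thus the maps in Lemma \ref{Inj} are bijective for $m=2,3$.

\begin{lmm}\label{Cover}
(1) The map $(\pi_3,\pi_5):V_2^p\otimes V_2^p\to V_3^p\oplus V_5^p$ is surjective.\\
(2) There is $\lambda\in\bC$ such that
$$(s,t)\mapsto(\pi_0s;\ \pi_2s,\pi_2t;\ \pi_3s,\pi_3t;\ \pi_4s,\pi_4t;\ \pi_6s+\lambda\pi_6t)$$
maps $(V_2^p\otimes V_2^p)\oplus(V_2^p\otimes V_3^p)$ onto $V_0\oplus(V_2^p)^{\oplus2}\oplus(V_3^p)^{\oplus2}\oplus(V_4^p)^{\oplus2}\oplus V_6^p$.
\end{lmm}

\pr
An element of $V_0\otimes H_0^{(1,n)}$ acts by Virasoro and lattice operators, so it acts only on the factors $H_k^\alpha$. Divide $\fg^{(2,m)}$ by all brackets of such elements with $\fg^{(1,m-n)}$, $n\in\bZ$. The quotient then has the form $\oplus_kV_k^p\otimes N^m_k$. By Lemma \ref{Inj}, the subspace we divide by contains each $V_k^p$ with the same multiplicity as $V_4\oplus V_2^p$ if $m=2$, and as $V_5\oplus V_3\oplus V_2^p$ if $m=3$. For those $k$ with $V_k^p\ne0$ we obtain the following table.
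$$\begin{array}{c|ccccccc}
k&0&2&3&4&5&6&7\\ \hline
\dim(\cL_k)_3&1&1&1&0&0&0&0\\
\dim(\cL_k)_4&2&2&1&1&0&0&0\\
\dim(\cL_k)_5&2&3&2&1&1&0&0\\
\dim(\cL_k)_7&4&7&5&3&2&1&1\\ \hline
\dim N_k^2&0&0&1&0&1&0&0\\
\dim N_k^3&1&2&2&2&1&1&1
\end{array}$$

Put $\alpha=(1,1)$, $\beta=(1,2)$, $\gamma=(2,3)$ and $\delta=(1,-2)$. The spaces $H_2^\alpha$, $H_2^\beta$, $H_3^\beta$ are one-dimensional. The corresponding summands of $\fg$ consist of the vectors $a\otimes e^\alpha$, $b\otimes\delta(-1)e^\beta$, $x\otimes e^\beta$ with $a,b\in V_2^p$ and $x\in V_3^p$.

For $m=2$, the quotient is spanned by the brackets $[a\otimes e^\alpha,b\otimes e^\alpha]$. The $k$-th component of such a bracket is $\pi_k(a\otimes b)$ tensored with a fixed vector of $N_k^2$. This proves (1).

In the same way, for $m=3$ there are $\xi_k,\eta_k\in N_k^3$ such that
$$(s,t)\mapsto(\pi_ks\otimes\xi_k+\pi_kt\otimes\eta_k)_k$$
is onto the quotient. Hence $\xi_0\ne0$, and $\xi_k,\eta_k$ form a basis of $N_k^3$ for each $k\in\{2,3,4\}$ with $V_k^p\ne0$. It remains to show that $\xi_6\neq0$ in $N^3_6=H_6^\gamma$, for then we can write $\eta_6=\lambda\xi_6$. Up to sign,
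$$Y(e^\alpha,z)\delta(-1)e^\beta=-z^{-4}e^\gamma+z^{-3}(\delta-\alpha)(-1)e^\gamma+\cdots.$$
The sixth component of $Y(a,z)b$ is $z^2w+\frac12z^3L(-1)w+\cdots$ with $w=\pi_6(a\otimes b)$, and $L(-1)w\otimes e^\gamma+w\otimes\gamma(-1)e^\gamma$ lies in the radical. So the sixth component of $[a\otimes e^\alpha,b\otimes\delta(-1)e^\beta]$ is $\pm w\otimes h(-1)e^\gamma$, where $h=\delta-\alpha+\frac12\gamma=(1,-\frac32)$. Since $(h,h)=3\ne0$, we get $\xi_6\ne0$.
\prend

Let $U$ be the subVOA generated by $V_2$. We do not yet know that the form is nonsingular on $U$. Recall that $C_2(U)$ contains $L(-1)U$ and $u_{-n}U$ for $u\in U$, $n\ge2$, and that it is stable under $u_0$ and $u_{-1}$.

\begin{prop}\label{Rel}
(1) $V_3=(V_2)_0V_2$, $V_4=(V_2)_{-1}V_2+L(-1)V_3$ and $V_5=(V_2)_{-2}V_2+L(-1)V_4$.\\
(2) There are $a^i,b^i,c^j\in V_2^p$ and $x^j\in V_3^p$ such that
$$\sum a^i_{-3}b^i+\sum c^j_{-2}x^j\in\theta+L(-1)V_5,\qquad \sum a^i_1b^i\in\bC\omega,\qquad\sum c^j_2x^j=0.$$
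(3) $V_5+V_6\subseteq C_2(U)$.
\end{prop}

\pr
(1) We have $V_n=V_n^p+L(-1)V_{n-1}+L(-2)V_{n-2}$, so the first two equalities follow from the surjectivity of $\pi_3$ and $\pi_4$ on $V_2^p\otimes V_2^p$. Modulo $L(-1)V_4+\omega_{-2}V_2$, the space $V_5$ is spanned by $V_5^p$ and $L(-2)V_3^p$, and \eqref{w1} gives
$$a_{-2}b\equiv\pi_5(a\otimes b)+\tfrac{17}{141}L(-2)\pi_3(a\otimes b)\qquad(a,b\in V_2^p).$$
Now apply Lemma \ref{Cover}(1).

(2) In Lemma \ref{Cover}(2), choose $(s,t)$ with image $(\1;0,\dots,0)$. Write $s=\sum a^i\otimes b^i$ and $\lambda t=\sum c^j\otimes x^j$. In the first of the three sums, the components with $k=2,3,4,6$ vanish, the component with $k=5$ lies in $L(-1)V_5$, and the component with $k=0$ is $\theta$ by \eqref{w3}. The other two assertions follow from $\pi_2s=\pi_2t=0$ and $\pi_0t=0$.

(3) By (1), $V_n\subseteq U$ for $n\le5$ and $V_5\subseteq C_2(U)$. For $a\in V_2^p$ and $x\in V_3^p$, \eqref{w2} gives
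$$a_0x\equiv\pi_4(a\otimes x)+\tfrac6{41}L(-2)\pi_2(a\otimes x)\pmod{L(-1)V_3}.$$
Hence $V_4=\bC L(-2)^2\1+(V_2)_0V_3$ by Lemma \ref{Cover}(2). For $a\in V_2$ and $x\in V_3$ we have $L(-2)a_0x=a_0L(-2)x-a_{-2}x\in C_2(U)$. By (2), $\theta\in C_2(U)$, and so $L(-2)^3\1\in C_2(U)$. Thus $L(-1)V_5+L(-2)V_4\subseteq C_2(U)$. Modulo $L(-1)V_5+L(-2)V_4$, we have $\pi_6(a\otimes b)\equiv a_{-3}b$ and $\pi_6(a\otimes x)\equiv a_{-2}x$ for $a,b\in V_2^p$ and $x\in V_3^p$. Therefore $V_6^p\subseteq C_2(U)$ by Lemma \ref{Cover}(2).
\prend

\begin{prop}\label{C2}
$C_2(U)=\sum_{n\ge5}U_n+L(-1)U$.
\end{prop}

\pr
We use a standard filtration argument; compare \cite{GN}. Let $F_p$ be the span of the monomials $u^1_{n_1}\cdots u^r_{n_r}\1$ with $u^i\in V_2\cup V_3$, $n_i\in\bZ$ and $\sum\wt(u^i)\le p$. By Proposition \ref{Rel}(1), $V_n\subseteq F_n$ for $n\le5$. By the associativity formula, the modes of an element of $F_n$ map $F_p$ into $F_{p+n}$.

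For $u,v\in V_2\cup V_3$, the commutator $[u_m,v_n]$ is a sum of modes of vectors of weight at most $\wt(u)+\wt(v)-1\le5$. So the modes in a monomial of $F_p$ commute modulo $F_{p-1}$. In particular, the monomial lies in $F_{p-1}$ if some $n_i\ge0$. By induction on $p$, $U$ is spanned by monomials with all $n_i<0$.

Hence the commutative algebra $U/C_2(U)$ is generated in degrees $2$ and $3$. A product of such generators of total degree at least $5$ has a factor of degree $5$ or $6$, so it vanishes by Proposition \ref{Rel}(3). Finally, $u_{-2}v$ has weight at least $5$ if $u$ and $v$ have positive weight. So $C_2(U)$ and $L(-1)U$ agree in weights at most $4$.
\prend

\section{Characters of modules and rationality}
We continue to assume (a). Let $E_{2k}$ be the Eisenstein series with constant term $1$. Let $\partial$ be the Serre derivative, which is $q\frac d{dq}-\frac k{12}E_2$ in weight $k$.

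\begin{prop}\label{Char}
Let $M=\oplus_{n\ge0}M_{h+n}$ be a $U$-module on which $L(0)$ is semisimple, with $m_n=\dim M_{h+n}<\infty$ and $m_0\ne0$. Then $h=0$, and the character $\chi_M=\sum m_nq^{h+n-1}$ equals $m_0J$.
\end{prop}

\pr
Identify $U$ with Zhu's square bracket VOA by the change of coordinate, and let $S(v)$ be the trace function on $M$ of the vector corresponding to $v\in U$. Then $S(\1)=\chi_M$. Zhu's recursion formulae \cite{Z} (see also \cite{DLM}) are the following identities of formal series, in which $G_{2k}$ is a fixed multiple of $E_{2k}$ and $S(v)$ is given the weight $\wt(v)$:
\begin{gather*}
S(u_0v)=0,\qquad S(u_{-2}v)=-\sum_{k\ge2}(2k-1)G_{2k}S(u_{2k-2}v),\\
S(L(-2)v)=\partial S(v)+\sum_{k\ge2}G_{2k}S(L(2k-2)v).
\end{gather*}

Apply $S$ to the relation in Proposition \ref{Rel}(2), using $a_{-3}b=\frac12(L(-1)a)_{-2}b$. By the last two assertions there, the left side gives a linear combination of $E_4S(\omega)=E_4\partial\chi_M$ and $E_6\chi_M$. So do the first three monomials of $\theta$, while $S(L(-2)^3\1)$ is $\partial^3\chi_M$ plus such a combination. Therefore
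\begin{equation}\label{mlde}
(\partial^3+\kappa E_4\partial+\kappa'E_6)\chi_M=0
\end{equation}
with constants $\kappa,\kappa'$ independent of $M$.

The operator in \eqref{mlde} sends $q^x$ to $Q_0(x)q^x+Q_1(x)q^{x+1}+\cdots$, where
$$Q_0(x)=x(x-\tfrac16)(x-\tfrac13)+\kappa x+\kappa',\qquad Q_1(x)=12x^2+(\tfrac43+240\kappa)x-504\kappa'.$$
Since $\chi_U=q^{-1}+O(q)$ is a solution, $Q_0(-1)=Q_1(-1)=0$. This gives $\kappa=-\frac{290}{279}$, $\kappa'=\frac{16}{31}$ and
$$Q_0(x)=(x+1)(x^2-\tfrac32x+\tfrac{16}{31}),\qquad Q_1(x)=12(x+1)(x-\tfrac{672}{31}).$$

For general $M$, put $x=h-1$. Then $Q_0(x)=0$ and $m_1Q_0(x+1)+m_0Q_1(x)=0$. Suppose $x\ne-1$. The quadratic factor of $Q_0$ has discriminant $\frac{23}{124}$, so $x$ is irrational. Using $x^2=\frac32x-\frac{16}{31}$, the second equation becomes
$$m_1\bigl(\tfrac{13}2x-\tfrac{63}{31}\bigr)-m_0\bigl(\tfrac{7134}{31}x+\tfrac{8256}{31}\bigr)=0.$$
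Its rational part gives $63m_1+8256m_0=0$, which is impossible. Hence $h=0$.

The operator in \eqref{mlde} sends $J$ to a cusp form of weight $6$, that is, to zero. Since $Q_0$ has no root in $\bZ_{\ge0}$, a solution in $q^{-1}\bC[[q]]$ is determined by its coefficient of $q^{-1}$. Thus $\chi_M=m_0J$.
\prend

\begin{prop}\label{Rat}
$U$ is simple, and every $\bN$-graded weak $U$-module is a direct sum of copies of $U$.
\end{prop}

\pr
By Proposition \ref{Char}, a nonzero submodule of $U$ has lowest weight $0$ and so contains $\1$. Hence $U$ is simple. If $w\neq0$ is a vector of a weak module with $L(-1)w=0$, then $u\mapsto u_{-1}w$ is a module homomorphism \cite{L}. So $w$ generates a copy of $U$.

Every nonzero $\bN$-graded weak module $M$ contains such a vector. Indeed, Zhu's algebra $A(U)$ is finite-dimensional by Proposition \ref{C2}. So the lowest nonzero level of $M$ contains a finite-dimensional simple $A(U)$-module, on which $L(0)$ is a scalar. By $C_2$-cofiniteness, the $U$-module that it generates has finite-dimensional weight spaces \cite{Bu}. By Proposition \ref{Char}, this module has lowest weight $0$ and zero weight one space. So $L(-1)$ kills its lowest weight space.

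Now let $N\subseteq M$ be the submodule generated by $\ker L(-1)$. It is graded, and it is a direct sum of copies of $U$. If $N\ne M$, then $M/N$ contains a copy of $U$; let $E\subseteq M$ be its inverse image. The operator $L(0)$ is locally finite on $E$, and $1$ is not an eigenvalue because $U_1=0$. Lift the vacuum of $E/N$ to a generalized eigenvector $w$ with eigenvalue $0$. Then $L(-1)w$ has generalized eigenvalue $1$, so it is zero. Thus $w\in N$, a contradiction.
\prend

Applying Proposition \ref{Rat} to the $U$-module $V$ and using $d_0=1$, we obtain $V=U$. Hence (a) implies (c) and the last assertion of Theorem \ref{Main1}. The implication (c)$\Rightarrow$(b) is a well-known consequence of Zhu's modular invariance theorem \cite{Z,DM}. Finally, (b) implies (a), since
\begin{align*}
20245856256&=864299970+\tbinom{196884}2,\\
4252023300096&=20245856256+196884\cdot21493760.
\end{align*}
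Theorem \ref{Main1} is now proved.

\section{Structure of the Griess algebra}
In this section $V$ is of moonshine type. For $a,b,c\in V_2$ we write
$$ab=R_ab=a_1b,\qquad(a|b)=\langle a,b\rangle,\qquad(a|b|c)=(ab|c),\qquad\bar a=(a|\omega).$$
The form $(a|b|c)$ is symmetric, $\omega a=2a$, and $\bar\omega=12$. Let $[a,b,c,d,e]$ be the average with signs of $\langle\1,a_3b_2c_1d_0e\rangle$ over all permutations of the five vectors.

\subsection{Trace formulae}
By Theorem \ref{Main1} and \cite{Z}, the trace function on $V$ of a primary vector of weight $k>0$ is a cusp form of weight $k$ for $SL_2(\bZ)$. So it vanishes for $k\le11$. In other words, the spaces $V_n$ are conformal $11$-designs \cite[Section 3]{Ho}. Under this condition Matsuo's trace formulae \cite[Theorem 2.1]{Ma} hold, with no assumption on $\Aut(V)$; see \cite[end of Section 2]{Ho}. Their coefficients depend only on the central charge and on $d_2$, so they are Norton's coefficients for $V^\natural$.

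Below, $\Cyc$ is the sum over cyclic permutations of the letters, and $\Sym$ is the sum of the distinct terms obtained by permuting them.

\begin{thm}[\cite{N,Ma,Ho}]\label{Trace}
There is a constant $\mu\ne0$, independent of $V$, such that the following hold on $V_2$:
\begin{align}
\tr R_a={}&32814\,\bar a,\tag{T1}\\
\tr R_aR_b={}&4620(a|b)+5084\,\bar a\bar b,\tag{T2}\\
\tr R_aR_bR_c={}&900(a|b|c)+620\Sym(a|b)\bar c+744\,\bar a\bar b\bar c,\tag{T3}\\
\tr R_aR_bR_cR_d={}&166(ab|cd)-116(ac|bd)+166(ad|bc)\notag\\
&+52\Sym(a|b)(c|d)+114\Sym(a|b|c)\bar d\notag\\
&+80\Sym(a|b)\bar c\bar d+104\,\bar a\bar b\bar c\bar d,\tag{T4}\\
\tr R_aR_bR_cR_dR_e={}&\Cyc\bigl(30(ab|c|de)+4(ad|c|be)-22(ae|c|bd)\bigr)\notag\\
&+\Cyc\bigl(20(ab|cd)-14(ac|bd)+20(ad|bc)\bigr)\bar e\notag\\
&+8\Sym(a|b|c)(d|e)+6\Sym(a|b)(c|d)\bar e\notag\\
&+14\Sym(a|b|c)\bar d\bar e+10\Sym(a|b)\bar c\bar d\bar e\notag\\
&+14\,\bar a\bar b\bar c\bar d\bar e+\mu\,[a,b,c,d,e].\tag{T5}
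\end{align}
\end{thm}

\subsection{Correlation functions and the proof of Theorem \ref{Main2}(1)}
An isomorphism of Griess algebras preserves $\omega$. It also preserves the form, since $\tr R_{ab}=65628(a|b)$ by (T1). We use it to identify $V_2$ with $V'_2$.

For $a^1,\dots,a^n\in V_2$, let $F_n$ be the rational function with expansion $\langle\1,Y(a^1,z_1)\cdots Y(a^n,z_n)\1\rangle$. It is homogeneous of degree $-2n$, has poles only along $z_i=z_j$, and is symmetric in the pairs $(a^i,z_i)$. Define $F'_n$ in the same way for $V'$.

\begin{prop}\label{Corr}
$F_n=F'_n$ for all $n$.
\end{prop}

\pr
We use induction on $n$, the case $n=0$ being trivial. Put $\Delta=F_n-F'_n$. The coefficient of $(z_1-z_2)^{-j-1}$ in the expansion of $F_n$ along $z_1=z_2$ is the correlation function with $a^1_ja^2$ inserted at $z_2$. For $j\ge1$, this vector lies in $V_0\oplus V_2$ and is determined by the Griess algebra. So $\Delta$ has at most simple poles by induction. Thus $\Delta\prod_{i<j}(z_i-z_j)$ is a homogeneous polynomial of degree $n(n-5)/2$, and $\Delta=0$ for $1\le n\le4$.

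For $n=5$, this polynomial is a constant $\psi(a^1,\dots,a^5)$, and $\psi$ is alternating. Taking the coefficient of $z_1^{-4}z_2^{-3}z_3^{-2}z_4^{-1}$ in the domain $|z_1|>\dots>|z_5|$ shows that $\psi$ is the difference of the forms $[a^1,\dots,a^5]$ of $V$ and $V'$. By (T5), this form is determined by the Griess algebra. So $\psi=0$.

Let $n\ge6$. By Proposition \ref{Rel}(1), the vectors of weight at most $4$ in $V$, and likewise in $V'$, are spanned by vectors $u_kv_l\1$ with $u,v\in V_2$. Hence, for $a,b,c\in V_2$ and $j\ge0$, there is a relation
\begin{equation}\label{red}
c_ja_0b=\sum_\nu u^\nu_{k_\nu}v^\nu_{l_\nu}\1\qquad(u^\nu,v^\nu\in V_2)
\end{equation}
of weight $4-j$ in $V$. The inner products of both sides with the vectors $u_kv_l\1$ are coefficients of functions $F_m$ with $m\le5$. Since the form of $V'$ is nonsingular, the same relation holds in $V'$.

The residue $\rho$ of $\Delta$ along $z_1=z_2$ is the difference of the two correlation functions with $a^1_0a^2$ inserted at $z_2$. For $i\ge3$, its polar part along $z_i=z_2$ is given by inserting the vectors $a^i_ja^1_0a^2$ with $j\ge0$. By \eqref{red}, this polar part is obtained from functions $F_{n-1}-F'_{n-1}$ by taking derivatives and Laurent coefficients, so it vanishes. Thus $\rho$ has no pole as a function of $z_2$. It tends to $0$ as $z_2\to\infty$, because $a^1_0a^2$ has positive weight. Hence $\rho=0$. By symmetry $\Delta$ has no poles at all, and it vanishes because its degree is negative.
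\prend

By Theorem \ref{Main1}, both VOAs are spanned by the monomials $a^1_{n_1}\cdots a^r_{n_r}\1$ with $a^i\in V_2$. By Proposition \ref{Corr}, these have the same inner products in $V$ and $V'$, so they satisfy the same linear relations. We obtain a linear isomorphism $V\to V'$ which fixes $\1$ and commutes with the modes of the generators. This proves Theorem \ref{Main2}(1).

\subsection{Rigidity and the proof of Theorem \ref{Main2}(2)}
Fix a nonsingular quadratic space $\cB=\bC\omega\perp W$ with $(\omega|\omega)=12$ and $\dim W=196883$, and an orthonormal basis $\{u^i\}$ of $\cB$. A symmetric trilinear form $f$ on $W$ extends to a symmetric form $(a|b|c)$ on $\cB$ by $(\omega|a|b)=2(a|b)$. It then defines a commutative product by $(ab|c)=(a|b|c)$.

Let $X\subseteq S^3W^*$ be the algebraic set of those $f$ for which (T1)--(T4) hold. The group $O(W)$ acts on $X$. Each VOA of moonshine type determines an orbit, and this orbit determines the VOA by Theorem \ref{Main2}(1).

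We extend a tangent vector $\phi\in S^3W^*$ to $\cB$ by $\phi(\omega,\cdot,\cdot)=0$, and we define operators $\Phi_a$ by $(\Phi_ab|c)=\phi(a,b,c)$. Thus $\Phi_a$ is the variation of $R_a$. The tangent vectors to the orbit of $f$ are
$$\phi^D(a,b,c)=(Da|b|c)+(a|Db|c)+(a|b|Dc),\qquad D\in\so(W).$$

\begin{lmm}\label{Gauge}
Let $f\in X$.\\
(1) The stabilizer of $f$ in $O(W)$ is finite, and the orbits of $f$ under $O(W)$ and $SO(W)$ are closed.\\
(2) After subtracting a suitable $\phi^D$, every tangent vector $\phi$ to $X$ at $f$ satisfies $\tr\Phi_aR_b=0$ for all $a,b\in\cB$.
\end{lmm}

\pr
Define $K(D)=\sum_iR_{u^i}DR_{u^i}$ on ${\rm End}(\cB)=\cB\otimes\cB$. Then
$$(K(a\otimes b)|c\otimes d)=(ac|bd),\qquad(K^2(a\otimes b)|c\otimes d)=\tr R_aR_cR_dR_b .$$
Antisymmetrizing in $a,b$ and using (T4), we get $K^2=282K$ on $\so(\cB)$. For skew $D$ we have $K(D)\omega=2\sum u^i(Du^i)=0$. So $K$ preserves $\so(W)$, and $4620-2K$ is invertible there.

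For $\phi=\phi^D$ we have $\Phi_a=R_{Da}+R_aD-DR_a$. Since $\tr R_bDR_a=(K(D)a|b)$, formula (T2) gives
\begin{equation}\label{gauge}
\tr\Phi_aR_b=\bigl((4620D-2K(D))a\,\big|\,b\bigr).
\end{equation}
Hence $\phi^D=0$ implies $D=0$, and the stabilizer is finite. All orbits in $X$ therefore have the same dimension, so they are closed.

For any tangent vector $\phi$, the linearizations of (T1) and (T2) show that $\tr\Phi_aR_b$ is a skew form which vanishes for $b=\omega$. By \eqref{gauge}, every such form comes from some $\phi^D$.
\prend

\begin{prop}\label{Rigid}
If $f\in X$ comes from a VOA of moonshine type, then every tangent vector to $X$ at $f$ is of the form $\phi^D$.
\end{prop}

\pr
By Lemma \ref{Gauge}, we may assume that $\tr\Phi_aR_b=0$ for all $a,b$, and we must show that $\phi=0$. We will compute one contraction of $\phi$ in two ways. For an expression $T$ which is trilinear in the letters $p,q,r$, put
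$$\{T\}=\sum_{i,j,k}\phi(u^i,u^j,u^k)\,T(u^i,u^j,u^k).$$
This does not change when $p,q,r$ are permuted. Our assumption says that $\{(pq|b)(r|a)\}=0$. Taking $b=\omega$, and using $\phi(\omega,\cdot,\cdot)=0$, we obtain the following rule:
\begin{quote}
$(*)$\quad $\{T\}=0$ if two of $p,q,r$ enter $T$ through their product or their inner product, or if $T$ has a factor $\bar p$, $\bar q$ or $\bar r$.
\end{quote}
Fix $x\in W$ and set
\begin{gather*}
I_0=\phi(x,x,x),\qquad I_1=\{(px|qx)(r|x)\}=\tr\Phi_xR_x^2,\\
I_2=\{(px|q|x(rx))\},\qquad I_3=\{(px|qx|rx)\}.
\end{gather*}

{\it Step 1: the linearization of (T3).} For $a,b,c\in\cB$ it reads
\begin{equation}\label{L3}
\{(pa|qb)(r|c)\}+\{(pb|qc)(r|a)\}+\{(pa|qc)(r|b)\}=900\,\phi(a,b,c).
\end{equation}
Taking $a=b=c=x$ gives $I_1=300I_0$.

Next take $(a,b,c)=(u^i,yu^i,z)$ with $y,z\in\cB$, and sum over $i$. The first term becomes $\{(r|z)\tr R_pR_qR_y\}$, which is zero by (T3) and $(*)$. The right side becomes $900\tr\Phi_zR_y=0$. The other two terms are equal, and we obtain
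\begin{equation}\label{E0}
\{(py|q|rz)\}=0\qquad(y,z\in\cB).
\end{equation}

Finally take $(a,b,c)=(u^i,x(xu^i),x)$ and sum. The first term becomes $\{(r|x)\tr R_pR_qR_x^2\}$, which is $50I_1+104I_0$ by (T4) and $(*)$. Thus $50I_1+104I_0+2I_2=900I_1$, and so $I_2=127448I_0$.

\smallskip
{\it Step 2: the linearization of (T4).} For the arguments $(a,x,c,x)$ it reads
\begin{align*}
&\tr\bigl(\Phi_aR_xR_cR_x+R_aR_x\Phi_cR_x+R_a\Phi_xR_cR_x+R_aR_xR_c\Phi_x\bigr)\\
&\quad=332\bigl((\Phi_xa|cx)+(ax|\Phi_xc)\bigr)-116\bigl((\Phi_ac|xx)+(ac|\Phi_xx)\bigr)\\
&\qquad+114\bigl(\bar a\,\phi(c,x,x)+\bar c\,\phi(a,x,x)\bigr).
\end{align*}
Put $(a,c)=(u^i,xu^i)$ and sum. On the left, each of the first two terms gives $I_3$. Each of the last two gives $\{(r|x)\tr R_pR_xR_qR_x\}$, which is $332I_1+104I_0$ by (T4) and $(*)$. On the right, the three groups of terms give
$$664I_1,\qquad-116(\tr\Phi_{xx}R_x+\tr R_xR_{\Phi_xx})=-116\cdot4620\,I_0,\qquad456I_0 .$$
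Hence $2I_3+208I_0=-535464I_0$, that is, $I_3=-267836I_0$.

The trilinear form $\{(pa|qb|rc)\}$ is symmetric in $a,b,c$, and by \eqref{E0} it vanishes if one argument is $\omega$. Since $x\in W$ was arbitrary, polarization gives
$$\{(pa|qb|rc)\}=-267836\,\phi(a,b,c)\qquad(a,b,c\in\cB).$$
Taking $(a,b,c)=(u^i,x(xu^i),x)$ and summing, we get
\begin{equation}\label{first}
\{\tr R_pR_xR_xR_qR_{rx}\}=-267836\,I_1=-80350800\,I_0.
\end{equation}

{\it Step 3: formula (T5).} Since $f$ comes from a VOA, we can also evaluate the left side of \eqref{first} by (T5), with $(a,b,c,d,e)=(p,x,x,q,k)$ and $k=rx$. By $(*)$ and \eqref{E0}, the five cyclic shifts in the first line of (T5) contribute as follows:
$$\begin{array}{lcr}
\{30(px|x|qk)+4(pq|x|xk)-22(pk|x|xq)\}&=&8I_2,\\
\{30(xx|q|kp)+4(xk|q|xp)-22(xp|q|xk)\}&=&-18I_2,\\
\{30(xq|k|px)+4(xp|k|qx)-22(xx|k|qp)\}&=&34I_3,\\
\{30(qk|p|xx)+4(qx|p|kx)-22(qx|p|kx)\}&=&-18I_2,\\
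\{30(kp|x|xq)+4(kx|x|pq)-22(kq|x|px)\}&=&8I_2.
\end{array}$$
Here we used, for example, $(px|x|qk)=(rx|q|x(px))$ and $(xx|q|kp)=(q(xx)|p|rx)$.

The only barred factor that can contribute is $\bar k=2(r|x)$. So the second line of (T5) gives $12I_1$, and the third gives $32I_1+24I_0$. The terms with two or more bars give zero. The alternating form vanishes because two of its arguments are equal. Therefore
$$\{\tr R_pR_xR_xR_qR_{rx}\}=34I_3-20I_2+44I_1+24I_0=-11642160\,I_0.$$
Comparison with \eqref{first} gives $I_0=0$ for every $x\in W$. Hence $\phi=0$.
\prend

Let $f\in X$ come from a VOA $V$ of moonshine type. An irreducible component of $X$ through $f$ is stable under the connected group $SO(W)$, so it contains the closed orbit $SO(W)f$. By Proposition \ref{Rigid}, its dimension is at most that of this orbit. Hence $SO(W)f$ is itself an irreducible component of $X$. As $X$ has finitely many components, there are finitely many $V$ up to isomorphism. Moreover, $\Aut(V)$ is the stabilizer of $f$ by Theorem \ref{Main2}(1), so it is finite.

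In an orthonormal basis of $W$, the set $X$ is defined over $\bQ$. So each of its components has a point over $\overline{\bQ}$. Thus $V_2$ has a basis containing $\omega$ whose structure constants lie in a number field $F$. For $\sigma\in\Aut(\bC/F)$, the twist of $V$ by $\sigma$ is of moonshine type and has the same structure constants in weight two. By Theorem \ref{Main2}(1), $V$ has a $\sigma$-semilinear automorphism fixing our basis of $V_2$. Now choose a basis of $V$ consisting of monomials in the modes of these vectors, applied to $\1$. Its structure constants are fixed by every $\sigma$, so they lie in $F$.

Theorem \ref{Main2} is now proved.

\section{Appendix}
Put $\gamma_n(w,z)=\sum_vY(v,w)Y(v,z)$, where $v$ runs over an orthonormal basis of $V_n$. The genus $g$ partition function of $V$ is the generating series
$$Z_{V,g}=\sum_{n_1,\dots,n_g}\langle\1,\gamma_{n_1}(w_1,z_1)\cdots\gamma_{n_g}(w_g,z_g)\1\rangle\,q_1^{n_1}\cdots q_g^{n_g}.$$
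Carpi and Codogni \cite{CC} conjecture that a self-dual VOA of CFT type is determined by these series. We prove this for VOAs of moonshine type.

\begin{prop}\label{Part}
If $V$ and $V'$ are of moonshine type and $Z_{V,g}=Z_{V',g}$ for all $g$, then $V\cong V'$.
\end{prop}

\pr
Let $f,f'\in X$ correspond to $V,V'$. Their $O(W)$-orbits are closed by Lemma \ref{Gauge}, and invariant polynomials separate closed orbits. By Theorem \ref{Main2}(1), it is therefore enough to show that every invariant polynomial takes the same value at $f$ and $f'$.

By the first fundamental theorem for $O(W)$, the invariants are generated by the complete contractions of copies of $f$. The projection onto $W$ is $a\mapsto a-\bar a\omega/12$, and $32814\,\omega=\sum u^iu^i$ by (T1). So these contractions are polynomials in the contractions of the form $(a|b|c)$ on $V_2$ along connected trivalent graphs.

If such a graph has first Betti number $g$, cut $g$ edges so as to obtain a tree with $2g$ leaves. The value of this tree at $a^1,\dots,a^{2g}$ is the inner product of $a^1$ with an iterated Griess product of the other vectors. This is an iterated Laurent coefficient of $F_{2g}$. Summing over orthonormal bases along the cut edges, we see that the value of the graph is determined by the coefficient of $q_1^2\cdots q_g^2$ in $Z_{V,g}$.
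\prend

Let $s_g$ be the slope of the effective cone of $\overline{\mathcal M}_g$. By \cite[Corollary 1.2]{CC}, if $s_g>6$ for all $g$, then every strongly rational holomorphic VOA of central charge $24$ with zero weight one space has the same partition functions as $V^\natural$. By Theorem \ref{Main1} and Proposition \ref{Part}, the conjectural bound $s_g>6$ for all $g$ therefore implies the uniqueness conjecture.

\end{document}
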